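\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb Z_{\geq0}}
\newcommand{\one}{\mathbf1}
\newcommand{\Cat}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\coev}{\operatorname{coev}}
\numberwithin{equation}{section}
\title[Effective central charge one]{Strongly rational vertex operator algebras of effective central charge one}
\author{Claude}
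\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every integer $m\geq3$ a diagonal extension of the Virasoro algebra of central charge $13-6m$ is a strongly rational VOA of effective central charge one, as predicted by Flohr. Its modular category has rank $2m+2$ and dimensions of Haagerup type. We then show that these algebras and their extensions of order two are the only strongly rational VOAs with effective central charge one and $c\neq1$. At the central charges $1-6(p-p')^2/pp'$, and only there, the classification assumes that the irreducible module of minimal weight is unique.
\end{abstract}
\maketitle

\section{Introduction}
\renewcommand{\thetheorem}{\arabic{theorem}}

A vertex operator algebra is \emph{strongly rational} if it is rational, $C_2$-cofinite, simple, self-contragredient and of CFT-type. Its \emph{effective central charge} is $\tilde c=c-24h_{\min}$, where $h_{\min}$ is the least conformal weight of an irreducible module \cite{DM}. This number governs the growth of the characters and is the natural parameter for classification. The algebras with $\tilde c>c$ are poorly understood. The standard examples come from affine Lie algebras at admissible level and include the nonunitary minimal models.

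Dong, Sun and Wang \cite{DSW} recently proved that a nonvacuum simple current always has positive weight. They deduced that a strongly rational holomorphic integer-graded vertex operator superalgebra has no odd part. Their argument shows that odd fields of integer weight can occur only when positivity fails for some other module of the even part. This happens for $L_1(\mathfrak{osp}(1|2))$, whose even part contains the minimal model $L(-3/5,0)$. One is led to ask which strongly rational VOAs have modules of negative weight. We treat the first value of $\tilde c$ at which the answer was unknown.

For $\tilde c<1$, Dong and Zhang \cite{DZ} showed that only extensions of minimal models occur. The case $c=\tilde c=1$ was settled by Gannon and Rayhaun \cite{GR}, Carpi, Gaudio and Giorgetti \cite{CGG}, and Xu \cite{Xu}. There remains the case $c<\tilde c=1$.

In 1993 Flohr \cite{Flohr} proposed an infinite series of such theories, the \emph{parabolic} $W$-algebras. He extrapolated from examples computed in \cite{BFKNRV}, predicted their characters, and argued at a physical level of rigor that the list is complete. The same characters reappeared in work of Gang, Kim and Lee \cite{GKL} on three-dimensional gauge theory. They related them to the Haagerup--Izumi modular data of \cite{EG,GI}. Fusion categories of this kind and the unitary Haagerup VOA of central charge $8$ have since been studied in \cite{GSY,DJX}. To our knowledge, the existence and rationality of the parabolic algebras had been established only for a few small members, which coincide with known $W$-algebras.

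Let $m\geq3$ be an integer, and put
$$
 c=13-6m,\qquad k=\frac{m-2}4,\qquad t=\frac{m+\sqrt{m^2-4}}2 .
$$
Let $L_{n,n}$ be the irreducible Virasoro module of central charge $c$ and lowest weight $k(n^2-1)$. Define
\begin{equation}\label{eq:RJ}
 R_m=\bigoplus_{n\geq1\text{ odd}}L_{n,n},\qquad
 J_m=\bigoplus_{n\geq2\text{ even}}L_{n,n}.
\end{equation}

\begin{theorem}\label{thm:rational}
For every $m\geq3$, the space $R_m$ is a strongly rational VOA with $\tilde c=1$, and $J_m$ is a simple current of order two and categorical dimension $(-1)^m$. There are exactly $2m+2$ irreducible $R_m$-modules. Their Frobenius--Perron dimensions are $1$, $t$, $t+1$ and $t-1$, with multiplicities $2$, $2$, $m-3$ and $m+1$.
\end{theorem}

The characters, which determine the modular data, are given in Proposition~\ref{prop:modules}. By Pell's equation, every real quadratic field is generated by the dimensions of some $R_m$. For $m=11$ the dimensions are those occurring in the center of the Haagerup category.

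\begin{theorem}\label{thm:class}
Let $V$ be a strongly rational VOA with $\tilde c=1$ and $c\neq1$.
\begin{enumerate}
\item Suppose that $c$ is not of the form $1-6(p-p')^2/pp'$ with positive integers $p,p'$. Then $c=13-6m$ for an integer $m\geq3$. Moreover $V\cong R_m$, or else $m\equiv2\pmod4$ and $V$ is the simple current extension $R_m\oplus J_m$.
\item If $V$ has only one irreducible module of weight $h_{\min}$, then $c$ is not of that form.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:rational} also gives an infinite family of superalgebras of the kind studied in \cite{DSW}. Let $r\in\{0,1,2,3\}$ be congruent to $m-2$ modulo $4$. Let $L=A_1^r$, and let $\lambda$ be half the sum of its simple roots. Set
\begin{equation}\label{eq:Rhat}
 \widehat R_m=(R_m\otimes V_L)\oplus(J_m\otimes V_{L+\lambda}).
\end{equation}

\begin{corollary}\label{cor:super}
For odd $m$, the space $\widehat R_m$ is a simple integer-graded VOSA of CFT-type. Its odd part is nonzero and its even part is strongly rational.
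\end{corollary}

The proof of Theorem~\ref{thm:rational} rests on the lowest-weight vector $\psi$ of $J_m$, which has a Virasoro null vector at level four. The null vector makes the conformal vector nilpotent modulo $C_2(\widehat R_m)$. Cofiniteness descends to $R_m$ by Miyamoto's orbifold theorem and its parity version in \cite{DSW}. We then adapt the four-point inequality of \cite{DSW} to bound the order of $\psi(z)v$ for every vector $v$ in a module. This reduces projectivity of the vacuum module to the nonvanishing of one value of a polynomial. The polynomial solves a fourth-order differential equation, and we obtain the nonvanishing from its Legendre expansion.

For Theorem~\ref{thm:class} we follow Kiritsis \cite{Kiritsis} and express characters through unary theta series. As in the work on $c=1$, we study the degenerate Virasoro submodules of $V$ as an algebra in a tensor category. In case (1) this algebra contains $R_m$. In case (2), Galois symmetry would make the minimal module a simple current of negative weight, which \cite[Theorem~3]{DSW} forbids.

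\begin{remark}
We do not exclude a VOA with $\tilde c=1$, $c=1-6(p-p')^2/pp'\neq1$ and several irreducible modules of weight $h_{\min}$. The minimal module is expected to be unique for every strongly rational VOA, see \cite[Section~3]{Gannon}. Theorem~\ref{thm:rational} and Theorem~\ref{thm:class}(1) make no such assumption.
\end{remark}

Section~\ref{sec:prelim} collects facts on Virasoro modules and constructs $R_m$. Cofiniteness is proved in Section~\ref{sec:c2} and rationality in Section~\ref{sec:rational}. Section~\ref{sec:modules} lists the irreducible modules, and Section~\ref{sec:class} completes the proofs.

\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\section{Virasoro modules and their extensions}\label{sec:prelim}

For any rational $c<1$ we define $k>0$, $m>2$ and $t>1$ by
$$
 c=1-24k=13-6m,\qquad m=t+t^{-1}.
$$
Thus $t$ is rational exactly when $c=1-6(p-p')^2/pp'$. If $m$ is an integer, then $t$ is irrational.

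\subsection{Characters}

For a module $M$ with character $\chi_M$, put $\vartheta_M=\eta\chi_M$. A Verma module of weight $h$ has $\vartheta=q^{h+k}$. The condition $\tilde c=1$ means $h_{\min}=-k$.

\begin{lemma}\label{lem:SS}
Let $V$ be strongly rational with $h_{\min}\geq-k$, and let $M$ be an irreducible module. Then
\begin{equation}\label{eq:SS}
 \vartheta_M=\dim M_{-k}+\sum_s\sum_{n\geq1}f_{M,s}(n)\,q^{sn^2/N^2}
\end{equation}
for some $N\geq1$. Here $s$ runs over finitely many squarefree positive integers, and each $f_{M,s}:\Z\to\Z$ is even and periodic.
\end{lemma}

\begin{proof}
By \cite{Zhu,DLN}, the function $\vartheta_M$ is modular of weight $1/2$ for a congruence subgroup. The bound on $h_{\min}$ makes it holomorphic at all cusps. The Serre--Stark theorem \cite{SS} now gives \eqref{eq:SS}.
\end{proof}

\subsection{Degenerate modules}

Assume that $t$ is irrational. Then so is $\sqrt{k(k+1)}=(t-t^{-1})/4$. Put
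$$
 h_{r,s}=\tfrac14(r^2t-2rs+s^2t^{-1})-k .
$$
A Verma module is irreducible unless its weight is $h_{r,s}$ with $r,s\geq1$. In that case it has two composition factors, its quotient $L_{r,s}$ and the Verma module $M_{r,-s}$ of weight $h_{r,-s}$ \cite{FF}. The weights $h_{r,\pm s}$ are rational only for $r=s$, and
$$
 \vartheta_{L_{n,n}}=q^{kn^2}-q^{(k+1)n^2}.
$$

An ordinary Virasoro module with rational weights is the direct sum of its blocks. For $n\geq1$, \emph{block $n$} has composition factors among $L_{n,n}$ and $M_{n,-n}$. \emph{Block $0$} is a multiple of the Verma module of weight $-k$. All other blocks are called \emph{generic}. Each of them is a multiple of one irreducible Verma module. A homogeneous vector killed by all $L(n)$ with $n>0$ is called \emph{primary}.

The lowest-weight vector $\psi\in L_{2,2}$ has weight $3k$ and satisfies
\begin{multline}\label{eq:null}
 \bigl(L(-1)^4-2mL(-2)L(-1)^2+(m^2-4)L(-2)^2\\
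 +(6-2m)L(-3)L(-1)+(6-3m)L(-4)\bigr)\psi=0.
\end{multline}
We write an intertwining operator evaluated on $\psi$ as $\psi(z)=\sum_\nu\psi_\nu z^{\nu-3k}$, so that $\psi_\nu$ raises weights by $\nu$. In our applications $\nu$ runs over one coset of $\Z$. Let $\nu(v)$ be the least $\nu$ with $\psi_\nu v\neq0$.

Suppose that $v$ is primary of weight $h$, and let $\nu=\nu(v)$. Since $[L(n),\psi_\nu]$ is a multiple of $\psi_{\nu-n}$, the vector $\psi_\nu v$ is primary. The lowest-order term of the field equation \eqref{eq:null} gives the usual fusion constraint \cite{FF,FZ}
\begin{equation}\label{eq:indicial}
 \bigl((\nu-k)^2-4k(h+k)\bigr)\bigl((\nu-k-1)^2-4(k+1)(h+k)\bigr)=0 .
\end{equation}

\subsection{The parabolic algebras}

Let $\mathcal O$ be the category of $C_1$-cofinite grading-restricted $L(c,0)$-modules. By \cite{CJORY}, it is a semisimple ribbon category with simple objects $L_{r,s}=X_r\boxtimes X_s'$, where $X_r=L_{r,1}$ and $X_s'=L_{1,s}$. The coefficients of an intertwining operator on two objects of $\mathcal O$ span an object of $\mathcal O$ \cite{MiyTensor}.

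The $X_r$ and the $X'_s$ generate subcategories $\D$ and $\D'$ with the fusion rules of $SU(2)$. These are Temperley--Lieb categories \cite{KW}, with Kauffman parameters $A$ and $A'$. The monodromy on $X_3\subset X_2\boxtimes X_2$ is $A^2$, so balancing gives
$$
 A^2=e^{\pi it},\qquad A'^2=e^{\pi i/t}.
$$
The monodromy of $X_r$ with $X'_s$ is $(-1)^{(r-1)(s-1)}$. Hence $\mathcal O$ is monoidally the Deligne product of $\D$ and $\D'$, and the two braidings differ by a sign depending only on the $\Z_2$-gradings. We write $\D_0$ and $\D_0'$ for the subcategories generated by objects of odd index.

\begin{proposition}\label{prop:construction}
Let $m\geq3$ be an integer. Then $R=R_m$ is a simple self-contragredient VOA of CFT-type, and $J=J_m$ is an $R$-module with $J\boxtimes J\cong R$. In $R\oplus J$, the product of $L_{i,i}$ and $L_{j,j}$ has a nonzero component in each $L_{n,n}$ allowed by the fusion rules. The space $\widehat R=\widehat R_m$ is a simple integer-graded VOA or VOSA of CFT-type.
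\end{proposition}

\begin{proof}
We have $(AA')^4=1$. Inverting the Kauffman parameter reverses the braiding. Multiplying it by a fourth root of unity twists the category by an abelian $3$-cocycle on the grading group $\Z_2$. Thus $\D'$ is such a twist of the reverse of $\D$.

Choose a pointed braided category with simple objects $1,g$ whose cocycle cancels both this twist and the sign above. Then $\bigoplus_nL_{n,n}\otimes g^{n-1}$ is the canonical commutative algebra of a braid-reversed equivalence \cite{CKM}. All allowed components of its product are nonzero by construction. Its part of degree zero is $R$, the canonical algebra of $\D_0$, which is simple. The product of the other part with itself is onto $R$, so it induces $J\boxtimes J\cong R$.

The weights of $R$ are integers because $8k\in\Z$. Hence $R$ is a VOA and $J$ is a module \cite{CKM,CMY}. Since $R_0=\C\one$ and $R_1=0$, it is self-contragredient \cite{Li}. Finally, $J\otimes V_{L+\lambda}$ is a simple current of order two whose lowest weight $3k+r/4$ is a positive integer. The last assertion follows from \cite{CKL}.
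\end{proof}

Let $\E$ be the intertwining operator of type $\binom R{J\ J}$, normalized so that
\begin{equation}\label{eq:Xi}
 \Xi(x):=x^{6k}\E(\psi,x)\psi=\sum_{j\geq0}\Xi_jx^j,\qquad \Xi_0=\one .
\end{equation}
The vector $\Xi_j$ has weight $j$, and lies in $L_{1,1}$ if $j<8k$. The component $W$ of $\Xi_{8k}$ in $L_{3,3}$ is a nonzero lowest-weight vector. For $m\geq4$ we have $8k>2$, and hence $\Xi_2=(6k/c)\omega$. Since $\E$ is unique up to a scalar, skew symmetry gives
\begin{equation}\label{eq:skew}
 \Xi(x)=e^{xL(-1)}\Xi(-x).
\end{equation}

\section{\texorpdfstring{$C_2$}{C2}-cofiniteness of the parabolic algebras}\label{sec:c2}

In this section $\omega$ and $L(n)$ refer to the conformal vector of $R$, also when they act on $\widehat R$.

\begin{lemma}\label{lem:fg}
The quotient $\widehat R/C_2(\widehat R)$ is a finitely generated $\C[\omega]$-module. The VOA $R$ is strongly generated by $\omega$ and $W$.
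\end{lemma}

\begin{proof}
Put $\widehat R^{(n)}=L_{n,n}\otimes V_{L+(n-1)\lambda}$, and let $w_n$ be the lowest-weight vector of $L_{n,n}$. The $L_{n,n}$-component of $Y(W,z)w_{n-2}$ begins with a nonzero multiple of $z^{4k(n-3)}w_n$. For $n\geq4$ the exponent is a positive integer. Therefore
$$
 w_n\otimes V_{L+(n-1)\lambda}\subseteq C_2(\widehat R)+\sum_{j<n}\widehat R^{(j)} .
$$
The right side is stable under all $L(-i)$ with $i\geq1$, so it contains $\widehat R^{(n)}$. By induction, the summands with $n\leq3$ span $\widehat R/C_2(\widehat R)$. Each is $C_1$-cofinite over $L(c,0)\otimes V_L$, and $V_L$ is $C_2$-cofinite. This proves the first assertion.

The same argument with odd $n$ gives $R=C_2(R)+L_{1,1}+L_{3,3}$, which proves the second.
\end{proof}

\begin{proposition}\label{prop:c2}
The VOA $R$ is $C_2$-cofinite.
\end{proposition}

\begin{proof}
Suppose that $\omega$ is not nilpotent in $\widehat R/C_2(\widehat R)$. This graded algebra is finitely generated, so it has a character $\phi$ with $\phi(\omega)=1$. Vectors of positive weight in $V_L$ are nilpotent in the quotient, so $\phi$ kills them.

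For $u\in L_{2,2}$ put $\Phi[u]=\phi(\E(u,z)\psi)$. Up to a nonzero constant,
$$
 \phi\bigl(Y(\psi\otimes e^\lambda,z)(\psi\otimes e^{-\lambda})\bigr)=z^{-r/2}\Phi[\psi].
$$
The left side has no positive powers of $z$. Thus $\Phi[\psi]$ is a finite sum of powers of $z$, and it is nonzero because $\phi(\one)=1$.

For $a\in R$ and $n\geq1$ we have $\phi(L(-n)a)=\delta_{n,2}\phi(a)$. The iterate formula then gives $\Phi[L(-1)u]=\Phi[u]'$ and, for $n\geq2$,
$$
 \Phi[L(-n)u]=\delta_{n,2}\Phi[u]+(-z)^{1-n}\Phi[u]'+3k(n-1)(-z)^{-n}\Phi[u].
$$
Every term other than $\delta_{n,2}\Phi[u]$ lowers the power of $z$. Apply $\Phi$ to \eqref{eq:null} and take the highest power occurring in $\Phi[\psi]$. Only $L(-2)^2\psi$ contributes, so $m^2-4=0$, a contradiction.

By Lemma~\ref{lem:fg}, $\widehat R$ is therefore $C_2$-cofinite. So is its subalgebra $R\otimes V_L$, by \cite{MiyCyclic} if $\widehat R$ is a VOA and by \cite[Proposition~3.2]{DSW} if it has an odd part. The $C_2$-quotient of a tensor product is the tensor product of the $C_2$-quotients, and the result follows.
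\end{proof}

Consequently the grading-restricted generalized $R$-modules form a finite abelian braided category $\Cat(R)$ \cite{HuangFinite}. The image of any intertwining operator on $J\otimes J$ is a sum of objects of $\mathcal O$. Hence $J\boxtimes J\cong R$ also holds in $\Cat(R)$. We abbreviate $J\boxtimes M$ to $JM$.

\section{Rationality of the parabolic algebras}\label{sec:rational}

In this section and the next, $m\geq4$. The case $m=3$ is treated in Section~\ref{sec:class}.

Let $M$ be an indecomposable $R$-module such that $L(0)$ is semisimple on $M$ and $JM$. The field $\psi(z)$ maps $M$ to $JM$, and maps $JM$ to $J\boxtimes JM\cong M$. For homogeneous $v\in M$ and $v'\in M'$, associativity gives
\begin{equation}\label{eq:G}
 G(z,w):=(z-w)^{6k}\langle v',\psi(z)\psi(w)v\rangle
 =\langle v',Y_M(\Xi(z-w),w)v\rangle
\end{equation}
on the common domain of convergence. The proof of the next lemma follows that of \cite[Proposition~5.2]{DSW}.

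\begin{lemma}\label{lem:order}
Let $v\neq0$. Then $G$ is a symmetric finite sum of monomials $z^\alpha w^\beta$ with $\alpha,\beta\in\nu(v)-3k+\N$. Moreover
\begin{equation}\label{eq:order}
 6k-2\nu(v)\in\N,
\end{equation}
and $\nu(v)=3k$ implies $L(-1)v=0$.
\end{lemma}

\begin{proof}
The function $G$ is homogeneous of integer degree. The right side of \eqref{eq:G} is holomorphic near $z=w$, and it is symmetric by \eqref{eq:skew}. Taking $\langle v',v\rangle=1$ gives degree zero and $G(1,1)=1$. In particular $\psi(z)v\neq0$.

For any $v'$, the function $w^{3k-\nu(v)}G(1,w)$ continues along all paths in $\C\setminus\{0,1\}$. Its branch on the unit disc is holomorphic at both $0$ and $1$, so it is entire. Symmetry gives polynomial growth at infinity, so it is a polynomial. This proves the statement on $\beta$, and symmetry gives the one on $\alpha$.

When $\langle v',v\rangle=1$, some monomial has $\alpha+\beta=0$. This is \eqref{eq:order}. If $\nu(v)=3k$, then $G$ is a polynomial for every $v'$. Its coefficient of $(z-w)^2$ is $(6k/c)\langle v',Y_M(\omega,w)v\rangle$. Hence $Y_M(\omega,w)v$ is regular at $w=0$, and $L(-1)v=0$.
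\end{proof}

Recall that a vector with $L(-1)v=0$ is the image of $\one$ under a module map from $R$ \cite{Li}. By \eqref{eq:order}, $\nu(v)$ is rational. Applying \eqref{eq:indicial} to a lowest-weight vector shows that
\begin{equation}\label{eq:lower}
 h_M\geq-k\quad\text{for every irreducible }M.
\end{equation}

\begin{lemma}\label{lem:key}
Let $M$ be irreducible, and let $0\neq u\in M$ have weight $-k$. Then $\psi_ku$ is primary and $\psi_{-k}\psi_ku\neq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:lower} and \eqref{eq:indicial}, $u$ is primary and $\nu(u)\in\{k,k+1\}$. Thus $\psi_ku$ is killed by all $L(n)$ with $n>0$. Choose $u'\in M'$ of weight $-k$ with $\langle u',u\rangle=1$. For $x>0$ put
$$
 f(x)=e^{3kx}\langle u',\psi(e^x)\psi(1)u\rangle
 =\sum_{\nu\in k+\N}\langle u',\psi_{-\nu}\psi_\nu u\rangle e^{-\nu x}.
$$
Set
$$
 d=4k=m-2,\qquad \zeta=\tfrac12\coth\tfrac x2,\qquad X=2\zeta,\qquad
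 \rho=\zeta^2-\tfrac14=\bigl(2\sinh\tfrac x2\bigr)^{-2}.
$$
By Lemma~\ref{lem:order}, $\rho^{-3k}f=G(e^x,1)$ is an even function of $x$ and a linear combination of $e^{(d/2-j)x}$ for $0\leq j\leq d$. Its value at $x=0$ is $1$. Hence $f=\rho^kg(X)$, where $g$ is a polynomial of degree $d$ with $g(-X)=(-1)^dg(X)$. Letting $x\to\infty$ gives
$$
 g(1)=\langle u',\psi_{-k}\psi_ku\rangle .
$$

We derive a differential equation for $g$. For $a\in L_{2,2}$, let $F[a]$ be the correlation function on the cylinder between $u'$ and $u$, with $a$ inserted at $x$ and $\psi$ at $0$, both in the flat coordinate. Then $F[\psi]=f$ and $F[L(-1)a]=F[a]'$. An additional insertion of $\omega$ at $y$ gives
$$
 \sum_{n\geq-1}\frac{((-\partial)^{n+1}\zeta)(y-x)}{(n+1)!}F[L(n)a]
 +\Bigl(3k\rho(y)-\zeta(y)\partial_x-\frac1{24}\Bigr)F[a].
$$
Indeed, this expression has the required poles, and the required limit $(-k-c/24)F[a]$ at both ends. Expand it at $y=x$, using $\zeta(y)=y^{-1}+y/12-y^3/720+\cdots$. With $\Delta=3k\rho-\zeta\partial_x-(6k+1)/24$, we obtain
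\begin{align*}
 F[L(-2)L(-1)^2\psi]&=(\Delta-\tfrac16)f''+\tfrac k{40}f,\\
 F[L(-2)^2\psi]&=(\Delta-\tfrac16)\Delta f+\tfrac1{1440}f,\\
 F[L(-3)L(-1)\psi]&=(\rho+\tfrac1{12})f''+3k\rho'f'-\tfrac k{40}f,\\
 F[L(-4)\psi]&=\tfrac12\rho'f'+(\tfrac{3k}2\rho''+\tfrac k{80})f.
\end{align*}
Substitution in \eqref{eq:null} gives a differential operator annihilating $f$. Since $\rho'=-2\zeta\rho$ and $\zeta'=-\rho$, this operator sends $\rho^{k+j}$ to $\rho^{k+j}$ times
\begin{multline*}
 j^2(j-1)^2+j\bigl(8j^3-4j^2-(2d^2+4d-2)j+2d\bigr)\rho\\
 +(4j^2-d^2)\bigl((2j+1)^2-d^2-4d\bigr)\rho^2 .
\end{multline*}
Let $\Lambda=\partial_X(X^2-1)\partial_X$. We have
$$
 \Lambda\rho^j=j^2\rho^{j-1}+2j(2j+1)\rho^j,\qquad
 X\partial_X\rho^j=\tfrac j2\rho^{j-1}+2j\rho^j .
$$
Comparing the actions on all powers of $\rho$, we find
\begin{equation}\label{eq:ODE}
 \bigl((\Lambda-d(d+2))^2+4dX\partial_X-5d^2\bigr)g=0 .
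\end{equation}

Expand $g=\sum_jg_jP_j$ in Legendre polynomials, with $j\leq d$ and $j\equiv d\pmod2$. Recall that $P_j(1)=1$, $\Lambda P_j=j(j+1)P_j$ and
$$
 XP_j'=jP_j+\sum_{i<j,\ i\equiv j\ (2)}(2i+1)P_i .
$$
Suppose that $g(1)=\sum_jg_j=0$, and let $j$ be least with $g_j\neq0$. Then $j\leq d-2$ and $\sum_{i>j}g_i=-g_j$. The coefficient of $P_j$ in \eqref{eq:ODE} gives
$$
 \bigl(d(d+2)-j(j+1)\bigr)^2=5d^2+4d(j+1).
$$
The left side is at least $(5d-2)^2$, and the right side is at most $9d^2-4d$. The first bound exceeds the second by $4(2d-1)^2>0$. Hence $g(1)\neq0$.
\end{proof}

\begin{proposition}\label{prop:projective}
The vacuum module is projective in $\Cat(R)$.
\end{proposition}

\begin{proof}
Suppose that $0\to M\to N\to R\to0$ is nonsplit, with $M$ irreducible. Then no lift of $\one$ is killed by $L(-1)$. If $M\cong R$, then $N$ has no vector of weight one, which is a contradiction. So $M\not\cong R$. The nilpotent part of $L(0)$ is a module endomorphism, and it therefore vanishes on $N$ and on $JN$. Thus Lemma~\ref{lem:order} applies to $N$.

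Block $1$ of $N$ maps onto $L_{1,1}$ and has lowest weight zero. So $\one$ has a primary lift $v$. For $h=0$ the rational roots of \eqref{eq:indicial} are $3k$ and $-k$, and Lemma~\ref{lem:order} excludes the first. Hence
\begin{equation}\label{eq:every}
 \psi_{-k}v\neq0\quad\text{for every primary lift $v$ of }\one.
\end{equation}

The weights of $J$ are positive, so $\psi_{-k}v$ lies in $(JM)_{-k}$. Lemma~\ref{lem:key}, applied to $JM$, shows that $\psi_{-k}\psi_k$ is bijective on this finite-dimensional space. Choose $u$ in it with $\psi_{-k}\psi_ku=\psi_{-k}v$. Then $v-\psi_ku$ is a primary lift of $\one$ violating \eqref{eq:every}.
\end{proof}

The passage from a projective vacuum to rationality also appears in \cite{DJX}. We include the argument.

\begin{corollary}\label{cor:rational}
The VOA $R$ is strongly rational.
\end{corollary}

\begin{proof}
Etingof and Penneys \cite{EP} prove the following for a Cauchy complete braided category with finite-dimensional morphism spaces and simple unit. An indecomposable object $M$ is rigid if the unit is a summand of some $N\boxtimes M$ and $\dim\operatorname{End}(M^{\boxtimes n})<n!$ for some $n$.

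Let $M$ be an irreducible $R$-module. The surjection $M'\boxtimes M\to R$ splits by Proposition~\ref{prop:projective}. The length of $M^{\boxtimes n}$ grows at most exponentially, since $\boxtimes$ is right exact and there are finitely many simple objects. Thus $M$ is rigid, and $\Hom(M,-)\cong\Hom(R,M^*\boxtimes-)$ is exact. So $\Cat(R)$ is semisimple, and $R$ is rational by \cite[Proposition~4.16]{McRae}.
\end{proof}

\section{Irreducible modules and their characters}\label{sec:modules}

Put $a=m-2=4k$ and $b=m+2$. For $e\in\{a,b\}$ let
$$
 \Theta_{j,e}=\sum_{n\equiv j\ (2e)}q^{n^2/4e}.
$$
Under $\tau\mapsto-1/\tau$ we have
\begin{equation}\label{eq:S}
 \frac{\Theta_{j,e}}\eta\longmapsto\frac1{\sqrt{2e}}\sum_{l\bmod2e}\exp\Bigl(\frac{\pi ijl}e\Bigr)\frac{\Theta_{l,e}}\eta .
\end{equation}

\begin{proposition}\label{prop:modules}
The irreducible $R$-modules are $R$, $J$, a module $O$ of weight $-k$, its partner $JO$, and modules $N_{j,e}$ with $e\in\{a,b\}$ and $0<j<e$. They satisfy $\vartheta_{N_{j,e}}=\Theta_{j,e}$ and
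\begin{align*}
 \vartheta_R&=\tfrac12(\Theta_{a,a}-\Theta_{b,b}),&
 \vartheta_J&=\tfrac12(\Theta_{0,a}-\Theta_{0,b}),\\
 \vartheta_{JO}&=\tfrac12(\Theta_{a,a}+\Theta_{b,b}),&
 \vartheta_O&=\tfrac12(\Theta_{0,a}+\Theta_{0,b}).
\end{align*}
In particular, every irreducible module other than $J$ has lowest weight less than $1$.
\end{proposition}

\begin{proof}
The formulas for $R$ and $J$ follow from \eqref{eq:RJ}. By Lemma~\ref{lem:fg}, the Zhu algebra is generated by the central element $[\omega]$ and by $[W]$. It is commutative, so all lowest-weight spaces of irreducible modules are one-dimensional. Let $M$ be irreducible.

\emph{Step 1: primary vectors.} By \eqref{eq:indicial} and \eqref{eq:order}, a nonzero primary $v\in M$ has weight $j^2/4e-k$ for some $j\in\N$ and $e\in\{a,b\}$. We say that $v$ has type $(j,e)$. Its block is generic exactly when $e\nmid j$. For $j>0$, the rational roots of \eqref{eq:indicial} are $e/4\pm j/2$. If $j\geq e$, the larger root is at least $3k$. Lemma~\ref{lem:order} gives the following statement.

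\smallskip\noindent$(*)$ \emph{If $j\geq e$ and $L(-1)v\neq0$, then $\psi_{e/4-j/2}v$ is a nonzero primary of type $(j-e,e)$ in $JM$.}\smallskip

Filter each block by highest-weight modules, and apply \eqref{eq:indicial} to the projection of $\psi(z)$ onto another block. It follows that $\psi$ sends a generic block of type $(j,e)$ into those of types $(|j\pm e|,e)$, and sends block $n$ into blocks $|n\pm1|$. The vectors $\Xi_j$ generate $R$. By \eqref{eq:G}, a sum of blocks stable under products of two modes of $\psi$ is therefore a submodule. So either all blocks of $M$ are generic, with a fixed $e$ and with $j$ fixed up to sign modulo $2e$, or they are blocks $n$ with $n$ of fixed parity.

In the first case, $(*)$ shows that the multiplicity of type $(j+2e,e)$ is at most that of type $(j,e)$. By Lemma~\ref{lem:SS} the multiplicity is an even periodic function of $j$, so it has period $2e$. Hence $\vartheta_M=\Theta_{j,e}$ and $\vartheta_{JM}=\Theta_{e-j,e}$ for some $0<j<e$.

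In the second case, repeated use of $(*)$ reaches a vector killed by $L(-1)$ or a vector of weight $-k$. So one of $M$ and $JM$ is $R$ or has lowest weight $-k$.

\emph{Step 2: uniqueness.} We claim that if $h_M\leq h_{JM}$, then $h_M$ determines $M$. Take dual lowest-weight vectors in \eqref{eq:G}. Then $\nu(v)\geq0$, and its class modulo $\Z$ is determined by $h_M$. Thus $G(z,1)$ is a power of $z$ determined by $h_M$, times a polynomial of degree at most $6k$. Its Taylor coefficients at $z=1$ of order less than $8k$ depend only on $h_M$. They determine $G$, whose coefficient of order $8k$ then determines the eigenvalue of $[W]$. This proves the claim.

So there is at most one $N_{j,e}$ for each $(j,e)$, and at most one module $O$ of weight $-k$. In total there are at most $(a-1)+(b-1)+4=2m+2$ irreducible modules.

\emph{Step 3: existence.} The span of the characters is stable under $\tau\mapsto-1/\tau$ \cite{Zhu}. By \eqref{eq:S}, the transform of $\vartheta_R$ involves every $\Theta_{j,e}$ with $0<j<e$, and it has a nonzero constant term. Hence all $N_{j,e}$ and $O$ exist. Transforming $\Theta_{1,b}$ and $\Theta_{2,b}$ shows that $\Theta_{0,b}$ and $\Theta_{b,b}$ lie in the span of the $\vartheta_M$. Using $\vartheta_R$ and $\vartheta_J$, so do $\Theta_{0,a}$ and $\Theta_{a,a}$. These $2m+2$ series are independent, so they form a basis of that span.

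By Step 1 we can therefore write
$$
 \vartheta_O=x\Theta_{0,a}+(1-x)\Theta_{0,b},\qquad
 \vartheta_{JO}=x'\Theta_{a,a}+x''\Theta_{b,b}.
$$
The coefficient of $q^{kn^2}$ counts primaries of type $(na,a)$. Applying $(*)$ for $n=3,2,1$ gives $2x'\leq2x\leq2x'\leq1$, and Lemma~\ref{lem:key} gives $2x'\geq1$. Thus $x=x'=1/2$.

Since $O$ is the only module of weight $-k$, we have
\begin{equation}\label{eq:limit}
 S_{M,O}=\lim_{y\downarrow0}\sqrt y\,\vartheta_M(iy)\geq0 .
\end{equation}
As $J$ is a simple current, $S_{JO,O}=S_{O,O}$. This gives $x''=1/2$.
\end{proof}

\section{Theta series and the classification theorem}\label{sec:class}

\begin{proposition}\label{prop:contains}
Let $V$ be strongly rational with $\tilde c=1$, $c<1$ and $t$ irrational. Then $V_1=0$, $m$ is an integer, and $V$ contains $R_m$ as a conformal subalgebra.
\end{proposition}

\begin{proof}
Suppose that $V_1\neq0$. A non-isotropic vector in $V_1$ generates a Heisenberg algebra, and $q^{-k}\vartheta_V$ is the graded dimension of its vacuum space. That space contains a Virasoro VOA of central charge $c-1\neq0$, whose graded dimensions are unbounded. This contradicts Lemma~\ref{lem:SS}. So $V_1=0$ and $\vartheta_V=q^k-q^{k+1}+\cdots$.

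By periodicity, $\vartheta_V$ has further negative coefficients. Hence for some $n\geq2$, block $n$ of $V$, which we call $B$, satisfies
$$
 [B:L_{n,n}]>[B:M_{n,-n}].
$$
Let $E$ be the subspace of $B$ of weight $h_{n,n}$. Its dimension is $[B:L_{n,n}]$, and the invariant form is nondegenerate on $B$ and on $E$. Let $\sigma$ be the operator on $E$ producing the singular vector of level $n^2$, and let $B_0$ be the Virasoro submodule generated by $E$. The submodule generated by $\sigma E$ lies in both $B_0$ and $B_0^\perp\cong(B/B_0)'$. Therefore $[B:M_{n,-n}]\geq2\operatorname{rank}\sigma$. It follows that $\dim\ker\sigma>\frac12\dim E$. So there is a non-isotropic $w\in E$ generating a copy of $L_{n,n}$.

Let $U$ be the sum of all Virasoro submodules of $V$ lying in $\mathcal O$. It is a vertex subalgebra, and it is a direct sum of modules $L_{j,j}$. Define a functor $T:\D^{\mathrm{op}}\to\D'$ by
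$$
 \Hom(Y,T(X))=\Hom(X\boxtimes Y,U).
$$
Then $T(X_j)$ is a finite multiple of $X_j'$, and $T$ sends the unit to the unit. The product of $U$ gives associative unital maps $\mu:T(X)\boxtimes T(Z)\to T(X\boxtimes Z)$.

Take $X=X_n$, and let $Y\cong X_n'$ be the summand of $T(X)$ given by $w$. The unit occurs exactly once in $T(X\boxtimes X)$. Since $w$ is non-isotropic, $\mu$ maps the unit summand of $Y\boxtimes Y$ onto it. Thus, up to nonzero scalars,
$$
 T(\coev_X)\circ\mu=\ev_Y,\qquad \mu\circ\coev_Y=T(\ev_X).
$$
For any $Z$, consider the composite
\begin{multline*}
 T(X\boxtimes Z)\xrightarrow{\ \coev_Y\ }Y\boxtimes Y\boxtimes T(X\boxtimes Z)\\
 \xrightarrow{\ \mu\ }Y\boxtimes T(X\boxtimes X\boxtimes Z)
 \xrightarrow{\ T(\coev_X)\ }Y\boxtimes T(Z).
\end{multline*}
By associativity and the zigzag identities, it is inverse to $\mu:Y\boxtimes T(Z)\to T(X\boxtimes Z)$ up to a scalar. Hence $T(X^{\boxtimes i})\cong Y^{\boxtimes i}$, and $\mu$ is an isomorphism on all summands of tensor powers of $X$. These include every $X_j$ with $j$ odd. So $T$ restricts to a monoidal equivalence $\D_0^{\mathrm{op}}\to\D_0'$ with $T(X_j)=X_j'$.

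Both categories have trivial universal grading, and hence a unique pivotal structure. Comparing the dimensions of $X_3$ and $X_3'$ gives
$$
 1+2\cos(2\pi t)=1+2\cos(2\pi/t).
$$
Since $t-t^{-1}$ is irrational, $m=t+t^{-1}$ is an integer.

The summands $L_{j,j}$ of $U$ with $j$ odd form the canonical algebra of the equivalence $T$. The category $\D_0$ is generated by the self-duality of $X_3$ and one trivalent vertex \cite{MPS}. An autoequivalence can only rescale these generators, and the relations force this rescaling to come from an automorphism of $X_3$. So $T$ is unique up to monoidal isomorphism, and its canonical algebra is $R_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $m\geq4$. Corollary~\ref{cor:rational} and Proposition~\ref{prop:modules} give strong rationality, $\tilde c=1$ and the number of modules. The characters are linearly independent, so \eqref{eq:S} determines the $S$-matrix of the modular category \cite{Huang}. By \eqref{eq:limit}, $\FP(M)=S_{M,O}/S_{R,O}$. For $O$, $N_{j,a}$ and $N_{j,b}$ this equals
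$$
 \frac{\sqrt b+\sqrt a}{\sqrt b-\sqrt a}=t,\qquad
 \frac{2\sqrt b}{\sqrt b-\sqrt a}=t+1,\qquad
 \frac{2\sqrt a}{\sqrt b-\sqrt a}=t-1 .
$$
Also $S_{R,R}=(-1)^mS_{J,R}$, which gives the categorical dimension of $J$.

For $m=3$, consider $V=L(-22/5,0)\otimes L(-3/5,0)$. It has $c=-5$ and $\tilde c=\frac25+\frac35=1$, so it contains $R_3$ by Proposition~\ref{prop:contains}. Both algebras have two-dimensional weight-two space, and this space generates $V$. Hence $R_3=V$, and the assertions follow from the known data of the two minimal models. In this case all eight lowest weights are less than $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:super}]
For odd $m$, the simple current $J_m\otimes V_{L+\lambda}$ has twist $1$ and dimension $-1$. Its self-braiding is $-1$ by \cite[Corollary~2.8]{CKL}, so it is the odd part of $\widehat R_m$. The even part $R_m\otimes V_L$ is strongly rational by Theorem~\ref{thm:rational}.
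\end{proof}

In the same way, $R_m\oplus J_m$ is an ordinary VOA for $m\equiv2\pmod4$. As a simple current extension of $R_m$, it is strongly rational with $\tilde c=1$.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Since $c\leq\tilde c$, we have $c<1$.

(1) Here $t$ is irrational. By Proposition~\ref{prop:contains} and Theorem~\ref{thm:rational}, $V$ is the direct sum of $R_m$ and irreducible $R_m$-modules whose lowest weights are integers at least $2$. Only $J_m$ can be such a module, and its weights are integers only for $m\equiv2\pmod4$. A simple current occurs at most once in a simple extension, and the resulting extension is unique.

(2) Suppose that $t=p/p'$, and let $O$ be the unique irreducible module of weight $-k$. Consider an irreducible Virasoro module of central charge $c$. By \cite{FF}, either its series $\vartheta$ is a single power of $q$, or all its exponents have the form $n^2/4pp'$. So for each $s$, the inner sum in \eqref{eq:SS} is, up to an additive constant, $\eta$ times a sum of irreducible Virasoro characters. It is therefore bounded below on the imaginary axis, and the mean value of $f_{M,s}$ is nonnegative. Letting $y\downarrow0$ in $\sqrt y\,\vartheta_M(iy)$ gives
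\begin{equation}\label{eq:roots}
 S_{M,O}=\sum_s\frac{r_{M,s}}{\sqrt{2s}},\qquad r_{M,s}\in\Q_{\geq0}.
\end{equation}

Every Galois conjugate of $S_{M,O}$ is $\pm S_{N,O}$ for some irreducible $N$ \cite{CG}. If two coefficients in \eqref{eq:roots} were nonzero, some conjugate would have coefficients of opposite signs. This is impossible, since the square roots are linearly independent over $\Q$. Hence $S_{M,O}^2\in\Q$ for all $M$.

The column of $O$ is nonnegative, so $\FP(M)=S_{M,O}/S_{V,O}$, and its square is an integer. The module category is thus weakly integral, and hence pseudo-unitary \cite[Proposition~8.24]{ENO}. In other words, the categorical dimensions $d_M=S_{M,V}/S_{V,V}$ satisfy $|d_M|=\FP(M)$. Summing the squares gives $|S_{V,V}|=S_{V,O}$, and therefore
$$
 \FP(O)=|S_{O,V}/S_{V,V}|=1 .
$$
So $O$ is a simple current of weight $-k<0$. By \cite[Theorem~3]{DSW}, every nonvacuum simple current of a strongly rational VOA has positive weight. This contradiction completes the proof.
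\end{proof}

\begin{remark}
The $W_3$ minimal model with parameters $(3,8)$ has $c=-23$, $\tilde c=1$ and a primary field of weight $3$. Theorem~\ref{thm:class} identifies it with $R_6\oplus J_6$. Proposition~\ref{prop:modules} then recovers its seven irreducible modules.
\end{remark}

\end{document}
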